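\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\db}{\overline\partial_b}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Pf}{\mathsf P}
\newcommand{\V}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\hB}{\widehat\Box}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[CR Paneitz forms and weakly pseudoconvex CR manifolds]{On CR Paneitz forms and the embeddability of weakly pseudoconvex CR manifolds}
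\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact connected orientable pseudoconvex CR manifold of dimension three. Nothing is assumed about the zeros of the Levi form, so $X$ may have points of infinite type and open Levi flat pieces. We extend the quadratic form of the CR Paneitz operator to this setting and prove the following. (I) $X$ can be CR embedded in some $\C^N$ if and only if $X$ is a single CR orbit and its Paneitz form is nonnegative. (II) A $C^\infty$ limit of embeddable pseudoconvex CR structures is embeddable, unless it contains a nonempty compact set which is a union of complex curves. (III) Along a sequence of embeddable pseudoconvex structures converging to a single CR orbit, the Kohn Laplacian of the Sobolev space $H^{1/2}$ has a uniformly bounded number of small positive eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

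\section{Introduction and statement of the main results}

Let $(X,T^{1,0}X)$ be a compact connected orientable pseudoconvex CR manifold of dimension three. We call $X$ embeddable if finitely many smooth CR functions embed it in some $\C^N$. Rossi's example \cite{Ro} shows that this can fail, and the global embedding problem consists of the following questions.

(I) Which condition on the CR structure decides whether $X$ is embeddable?

(II) Is a limit of embeddable CR structures embeddable?

(III) Is there a closed range estimate for $\db$ on embeddable manifolds whose constants are controlled by $X$ itself, without reference to an embedding or a filling?

For strongly pseudoconvex $X$, embeddability is equivalent to the closed range property of $\db$ (Boutet de Monvel \cite{BdM}, Burns \cite{Bu}, Kohn \cite{Ko86}). Chanillo, Chiu and Yang \cite{CCY} brought the CR Paneitz operator ${\rm P}$ into question (I): $X$ is embeddable if ${\rm P}\geq0$ and the CR Yamabe constant is positive. On embeddable $X$, Hsiao \cite{Hs} proved that ${\rm P}$ has closed range and discrete spectrum, and Takeuchi \cite{Ta20} proved that ${\rm P}\geq0$, with kernel the CR pluriharmonic functions. For non-embeddable examples see \cite{Ta24,HT}. For deformations of a strongly pseudoconvex structure, (II) was answered by Lempert \cite{Le} for boundaries in $\C^2$ and by Epstein \cite{Ep} in general.

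Less is known when the Levi form has zeros. The operator ${\rm P}$ is then undefined, and the Heisenberg calculus used in \cite{Ep} is not available. Christ \cite{Ch} proved that $X$ is embeddable if it is of finite type and $\db$ has closed range. Baracco \cite{Ba}, answering a question of Kohn and Nicoara \cite{KN}, proved that an embeddable $X$ bounds a compact complex surface, and hence that $\db$ has closed range. In this paper we answer (I), (II) and (III) for all pseudoconvex $X$, with no hypothesis on the type.

We need some notation to state the results. Let $H\subset TX$ be the real plane field underlying $T^{1,0}X\oplus T^{0,1}X$. Fix a real one form $\theta$ with kernel $H$, a real vector field $T$ with $\theta(T)=1$, and a Hermitian metric on $T^{1,0}X$. Let $Z$ be a local unit section of $T^{1,0}X$ and let $\theta,\theta^1,\theta^{\ol1}$ be the coframe dual to $T,Z,\ol Z$. Put
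\[
dV=i\theta\wedge\theta^1\wedge\theta^{\ol1},\qquad \theta\wedge d\theta=\ell\,dV .
\]
\emph{Pseudoconvex} means that $\theta$ can be chosen with $\ell\geq0$. We always make such a choice and orient $X$ by $dV$. We regard $(0,1)$ forms as the one forms which are multiples of $\theta^{\ol1}$, so that $\db u=(\ol Zu)\theta^{\ol1}$ and $\partial_bu=(Zu)\theta^1$.

We say that $X$ is a \emph{single CR orbit} if any two points can be joined by a piecewise integral curve of sections of $H$. By Sussmann's theorem \cite{Su}, an orbit is either open or an immersed complex curve. Thus $X$ is a single CR orbit if and only if no nonempty compact subset of $X$ is a union of complex curves. This always holds if $X$ is of finite type.

For complex one forms $\alpha,\beta$ put
\begin{equation}\label{e-Q}
Q(\alpha,\beta)=\int_X\alpha\wedge d\ol\beta,\qquad Q(\alpha)=Q(\alpha,\alpha).
\end{equation}
This form is Hermitian by Stokes' theorem, and it is bounded on the Sobolev space $H^{1/2}$.

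\begin{defn}
Let $\V=\{u\in H^{1/2}(X);\ \db u\in H^{1/2}\}$. The \emph{Paneitz form} of $X$ is
\begin{equation}\label{e-P}
\Pf(u)=\sup_{\lambda\in C^\infty(X)}\bigl(-Q(\db u+\lambda\theta)\bigr)\in\ ]-\infty,+\infty],\qquad u\in\V .
\end{equation}
We write $\Pf\geq0$ if $\Pf(u)\geq0$ for every $u\in\V$.
\end{defn}

By continuity, the supremum may be taken over all one forms of class $H^{1/2}$ which vanish on $T^{1,0}X$ and agree with $du$ on $T^{0,1}X$. Hence $\Pf$ depends only on the oriented CR manifold $X$. If $X$ is strongly pseudoconvex, then $\Pf(u)=({\rm P}u\,|\,u)$ for smooth $u$, and $\Pf\geq0$ is the usual nonnegativity of ${\rm P}$ (Proposition~\ref{p-strict}).

Our main result is the following.

\begin{thm}\label{t-main}
Let $X$ be a compact connected orientable pseudoconvex CR manifold of dimension three. Then $X$ is embeddable if and only if $X$ is a single CR orbit and $\Pf\geq0$.
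\end{thm}

\begin{rem}
When $X$ is embeddable, a smooth function $u$ satisfies $\Pf(u)=0$ if and only if it extends to a pluriharmonic function on a complex surface bounded by $X$ (Theorem~\ref{t-bound}). So the description of ${\rm Ker\,P}$ in \cite{Ta20} also survives the degeneration of the Levi form.
\end{rem}

In the next two theorems, convergence means $C^\infty$ convergence of line subbundles of $\C TX$. The plane field $H$ is allowed to vary.

\begin{thm}\label{t-closed}
Let $T^{1,0}_jX$, $j=1,2,\ldots$, be embeddable pseudoconvex CR structures on $X$ converging to a CR structure $T^{1,0}X$. Then $(X,T^{1,0}X)$ is embeddable if and only if it is a single CR orbit. In particular, every limit of finite type is embeddable.
\end{thm}

\begin{rem}
The condition on orbits cannot be dropped from either theorem, as an example of Diederich and Ohsawa \cite{DO} shows. Let a cocompact torsion free group $\Gamma$ of automorphisms of the unit disc $\Delta$ act on $\Delta\times\ol\Delta$ by $(z,w)\mapsto(\gamma(z),\ol{\gamma(\ol w)})$. The function
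\[
\delta=\frac{(1-|z|^2)(1-|w|^2)}{|1-zw|^2}
\]
is invariant, and $-\log\delta$ is a strictly plurisubharmonic exhaustion of $(\Delta\times\Delta)/\Gamma$. The embeddable hypersurfaces $\{\delta=1/j\}$ converge to the Levi flat boundary $\{\delta=0\}$. This boundary satisfies $\Pf\geq0$ by Theorem~\ref{t-bound}, but it is not embeddable.
\end{rem}

Both theorems rest on a spectral estimate. In Section~\ref{s-prelim} we fix inner products on $H^{1/2}$ adapted to $T$. Let $\db^\dagger$ be the formal adjoint of $\db$ for these inner products and put $\hB=\db^\dagger\db$.

\begin{thm}\label{t-spec}
Let $T^{1,0}_jX$ be pseudoconvex CR structures with nonnegative Paneitz forms, converging to a structure $T^{1,0}X$ which is a single CR orbit. There are $c>0$ and $n_0\in\mathbb N$ such that the following holds for $T^{1,0}X$, and for $T^{1,0}_jX$ when $j$ is large. The operator $\hB$ is essentially self-adjoint in $H^{1/2}(X)$, and its spectral projection for the interval $]0,c[$ has rank at most $n_0$. In particular, $\db$ has closed range in $H^{1/2}$.
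\end{thm}

The condition $\Pf\geq0$ gives information about $u$ only when a certain second order derivative $D\db u$ is divisible by $\ell^{1/2}$. Moreover $D$ differs from the $L^2$ adjoint of $\db$ by a term of order zero, which cannot be neglected in the absence of subelliptic estimates. Our main observation is that $D$ agrees with the adjoint of $\db$ in $H^{1/2}$ up to a term which \emph{can} be neglected (Lemma~\ref{l-adj}). In this space we correct an arbitrary $u$ so that $D\db u$ becomes divisible, with no loss of derivatives. This is done in Section~\ref{s-spec}. In Section~\ref{s-jets} we pass from closed range to an embedding by duality.

The idea of bounding the spectrum of the Kohn Laplacian by means of ${\rm P}$ is from \cite{CCY}. The weighted microlocal estimates of Section~\ref{s-micro} follow the methods of Kohn \cite{Ko73,Ko86} and Nicoara \cite{Ni}. The proof that $\Pf\geq0$ on a boundary adapts Takeuchi's harmonic extension argument \cite{Ta20}.

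\section{Preliminaries}\label{s-prelim}

All vector bundles are Hermitian and carry a unitary connection $\nabla$. We write $(\,\cdot\,|\,\cdot\,)$ and $\norm{\cdot}$ for the $L^2$ inner product and norm given by $dV$, and $A^*$ for the formal $L^2$ adjoint of $A$. We use freely the pseudodifferential calculus, microlocal elliptic regularity and the sharp G\aa rding inequality; see \cite[Chapter XVIII]{Ho} and \cite{Tay}. We say that $A=I$ near a conic set if $\WF(I-A)$ does not meet this set.

The symbol of a vector field $W$ is $i\xi(W)$. Put $p(\xi)=\xi(\ol Z)$ and let $\tau(\xi)=-\xi(T)$ be the symbol of $iT$. The characteristic set of $\db$ is
\[
\Sigma=\{\xi\neq0;\ p(\xi)=0\}=\Sigma^+\cup\Sigma^-,\qquad \Sigma^\pm=\Sigma\cap\{\pm\tau>0\}.
\]
Note that $\theta(x)\in\Sigma^-$.

Fix a smooth positive function on $T^*X\setminus0$, homogeneous of degree one, which is everywhere $\geq|\tau|$ and equals $|\tau|$ in a conic neighbourhood of $\Sigma$. On each bundle fix a self-adjoint classical pseudodifferential operator $\Lambda\geq1$ with this scalar principal symbol. We define the Sobolev norms by $\norm{g}_s=\norm{\Lambda^sg}$. Thus
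\[
\db^\dagger=\Lambda^{-1}\db^*\Lambda .
\]
By Friedrichs' lemma, $C^\infty(X)$ is dense in $\V$ for the norm $\norm{u}_{1/2}+\norm{\db u}_{1/2}$.

\begin{defn}
A first order differential operator $L$ between bundles of equal rank is of \emph{type $+$} if, in suitable local unitary frames, it is $\ol Z$ plus a smooth matrix. It is of \emph{type $-$} if the same holds with $Z$ in place of $\ol Z$.
\end{defn}

Such an operator is elliptic outside $\Sigma$. The operator $\db$ is of type $+$ and $\db^*$ is of type $-$.

\begin{lem}\label{l-R}
Let $L$ be of type $+$ or $-$. Let $R$ be a pseudodifferential operator of order one, acting on the same bundle, whose symbol is $O(1+|p|)$. Then for $s\in\R$ and smooth $g$,
\[
\norm{Rg}_s\leq C\bigl(\norm{Lg}_s+\norm{g}_{s+1/2}\bigr).
\]
This applies to every classical $R$ whose principal symbol vanishes on $\Sigma$.
\end{lem}

\begin{proof}
For large $C$, the symbol of $CL^*\Lambda^{2s}L-R^*\Lambda^{2s}R$ is nonnegative modulo symbols of order $2s+1$. Apply the sharp G\aa rding inequality. For the last statement, note that the real and imaginary parts of $p$ are defining functions for $\Sigma$.
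\end{proof}

We next compute $Q$. Define an operator $D$ from $(0,1)$ forms to functions by
\[
\theta\wedge d\psi=i(D\psi)\,dV .
\]
Then $D(a\theta^{\ol1})=-Za$ up to a term of order zero. So $D$ is of type $-$, and $D-\db^*$ has order zero. For $(0,1)$ forms $\psi,\psi'$ and functions $\lambda,v$, we have
\begin{equation}\label{e-Qparts}
Q(\psi,\lambda\theta)=i(D\psi\,|\,\lambda),\qquad
Q(\psi,\psi')=(\psi\,|\,\cT\psi'),\qquad
Q(\psi,\partial_bv)=(\psi\,|\,A\partial_bv),
\end{equation}
where $\cT-i\nabla_T$ and $A$ are bundle maps. The first formula is Stokes' theorem. The other two follow from
\[
a\theta^{\ol1}\wedge d(\ol b\,\theta^1)=a\,\ol{iTb}\,dV+a\ol b\,\theta^{\ol1}\wedge d\theta^1,\qquad
a\theta^{\ol1}\wedge d(\ol b\,\theta^{\ol1})=a\ol b\,\theta^{\ol1}\wedge d\theta^{\ol1}.
\]
In particular, for $\psi\in H^{1/2}$ and smooth $\lambda$,
\begin{equation}\label{e-Qexp}
Q(\psi+\lambda\theta)=Q(\psi)+2\re\bigl(i(D\psi\,|\,\lambda)\bigr)+\int_X\ell|\lambda|^2dV .
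\end{equation}
Completing the square, we obtain the form in which we shall use $\Pf\geq0$:
\begin{equation}\label{e-use}
\text{if }\Pf\geq0,\ u\in\V\text{ and }D\db u=\ell^{1/2}G\text{ with }G\in L^2,\text{ then }Q(\db u)\leq\norm{G}^2 .
\end{equation}

\begin{lem}\label{l-adj}
The operator $R=D^*\Lambda-\Lambda\db$ has order one, and its principal symbol vanishes on $\Sigma$.
\end{lem}

\begin{proof}
The symbols of order two cancel, since $D^*-\db$ has order zero. For any function $v$, the form $dv=\db v+\partial_bv+(Tv)\theta$ is closed, so $Q(\psi,dv)=0$ for all $\psi$. By \eqref{e-Qparts} this says $(D\psi\,|\,iTv)=(\psi\,|\,\cT\db v+A\partial_bv)$, that is,
\[
D^*\circ iT-\cT\db=A\partial_b .
\]
Microlocally near $\Sigma^\pm$ we have $\Lambda=\pm iT+S$ on functions and $\Lambda=\pm\cT+S'$ on forms, with $S,S'$ of order zero. There $R=\pm A\partial_b+D^*S-S'\db$, and the principal symbol of each term vanishes on $\Sigma$.
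\end{proof}

The next proposition only serves to identify $\Pf$. It is not used in the proofs.

\begin{prop}\label{p-strict}
Suppose that $\ell=1$ and that $T$ is the Reeb field of $\theta$. Let ${\rm P}u=(u_{\ol111}+iA_{11}u_{\ol1})_{\ol1}$ be the CR Paneitz operator. Then $\Pf(u)=({\rm P}u\,|\,u)$ for $u\in C^\infty(X)$. If this is nonnegative for all smooth $u$, then $\Pf\geq0$.
\end{prop}

\begin{proof}
By \eqref{e-Qexp}, $\Pf(u)=\norm{D\db u}^2-Q(\db u)$ if $D\db u\in L^2$, and $\Pf(u)=+\infty$ otherwise. The structure equations of the Tanaka--Webster connection give $D\db u=-u_{\ol11}$ and $Q(\db u)=-i\int u_{\ol1}\ol u_{10}\,dV$. Using the identities $f_{1\ol1}-f_{\ol11}=if_0$ and $f_{01}-f_{10}=A_{11}f_{\ol1}$ of \cite{Lee} and integrating by parts, we get
\[
({\rm P}u\,|\,u)=\int\bigl(u_{\ol11}\ol u_{\ol11}-iA_{11}u_{\ol1}\ol u_{\ol1}\bigr)dV=\norm{u_{\ol11}}^2+i\int u_{\ol1}\ol u_{10}\,dV=\Pf(u).
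\]
Now let $u\in\V$ with $D\db u\in L^2$, and let $J_n$ be Friedrichs mollifiers. The symbols of $[D\db,J_n]$ are $O(1+|p|)$ uniformly in $n$. By Lemma~\ref{l-R} these commutators are uniformly bounded from $\V$ to $L^2$. They tend to zero on smooth functions, hence on $\V$. Therefore $\Pf(J_nu)\to\Pf(u)$.
\end{proof}

\section{Microlocal analysis for $\db$}\label{s-micro}

In Sections~\ref{s-micro}, \ref{s-spec} and \ref{s-jets} we assume that $X$ is pseudoconvex and is a single CR orbit.

For a section $g$ of a bundle put $\nabla'g=\theta^1\otimes\nabla_Zg$ and $\nabla''g=\theta^{\ol1}\otimes\nabla_{\ol Z}g$. Since $[Z,\ol Z]=-i\ell T$ modulo $\C H$,
\begin{equation}\label{e-comm}
\nabla''^*\nabla''-\nabla'^*\nabla'=i\nabla_{\ell T+Y}+\text{(order zero)},
\end{equation}
where $Y$ is a real section of $H$ which does not depend on the bundle. Explicitly, $i(\ell T+Y)=-[Z,\ol Z]-({\rm div}\,Z)\ol Z+({\rm div}\,\ol Z)Z$. Let $J$ be the complex structure of $H$. For real functions $\varphi$ put
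\[
\cL\varphi=-2\re(\db^*\db\varphi)-(JY)\varphi .
\]
Thus $\cL$ is $Z\ol Z+\ol ZZ$ plus a real section of $H$. We obtain a weight by a duality argument in the style of Sullivan \cite{Sul}.

\begin{lem}\label{l-weight}
There are $\varphi\in C^\infty(X,\R)$ and $C_0>0$ such that $\cL\varphi>1-C_0\ell$ on $X$.
\end{lem}

\begin{proof}
It is enough to find $\varphi$ with $\cL\varphi>0$ on $K=\{\ell=0\}$. If there is none, the Hahn--Banach theorem gives a probability measure $\mu$ on $K$ with $\int\cL\varphi\,d\mu=0$ for all $\varphi$. Let $S$ be its support.

We claim that if a smooth real function $r$ has a local maximum on $S$ at $x_0$, then $Zr(x_0)=0$. Suppose not. After subtracting $r(x_0)+|x-x_0|^2$, we find a coordinate ball $U$ about $x_0$ such that $r(x_0)=0$, $r<0$ on the rest of $S\cap\ol U$, and $Zr\neq0$ on $\ol U$. For small $a>0$, the set $S_a=S\cap\ol U\cap\{r\geq-a\}$ is a compact subset of $U$. Let $\chi\in C^\infty_0(U)$ equal $1$ near $S_a$. Let $F(y)=e^{-1/(y+a)}$ for $y>-a$ and $F(y)=0$ for $y\leq-a$, and put $\varphi=\chi F(r)$. Then $\cL\varphi=0$ on $S\setminus S_a$, while on $S_a$
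\[
\cL\varphi=2F''(r)|Zr|^2+F'(r)\cL r .
\]
As $a\to0$, the ratio $F''/F'$ tends to $+\infty$ uniformly on $]-a,0]$. So for small $a$ we have $\cL\varphi\geq0$ on $S$ and $\cL\varphi(x_0)>0$. This contradicts the choice of $\mu$ and proves the claim.

Bony's theorem \cite[Th\'eor\`eme 2.1]{Bo} states that a closed set is invariant under the flow of any Lipschitz vector field orthogonal to all its exterior normals. By the claim, it applies to $S$ and every section of $H$. Hence $S=X$ and $\ell\equiv0$. But then $H$ is integrable, and $X$ is not a single orbit.
\end{proof}

We fix $\varphi$ and $C_0$. In the estimates below, the assumption on orbits is used only through Lemma~\ref{l-weight}. The letter $t$ denotes a parameter $\geq1$. Constants written $C$ do not depend on $t$, and constants written $C_t$ may. Put
\[
M(g)=\norm{\ell^{1/2}\Lambda^{1/2}g}^2=\re(\ell\Lambda g\,|\,g)+O(\norm{g}^2).
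\]

\begin{lem}\label{l-basic}
Let $L$ be of type $\varepsilon\in\{+,-\}$. For $g\in H^1$ and $t\geq1$,
\begin{equation}\label{e-basic}
t\norm{g}^2+\varepsilon\re(i\ell\nabla_Tg\,|\,g)\leq M(g)+C\norm{e^{t\varphi}Le^{-t\varphi}g}^2+C\norm{g}^2+C_t\norm{g}^2_{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $g$ is smooth. Let $\varepsilon=+$ and put
\[
a=\nabla''g-t\,\db\varphi\otimes g,\qquad b=\nabla'g+t\,\partial_b\varphi\otimes g .
\]
Then $\norm{a}\leq\norm{e^{t\varphi}Le^{-t\varphi}g}+C\norm{g}$. In $\norm{a}^2-\norm{b}^2$ the terms quadratic in $t$ cancel, and the linear terms add up to $-2t\re(\db|g|^2\,|\,\db\varphi)$. Moreover $i\nabla_Yg=-t\bigl((JY)\varphi\bigr)g+O(|a|+|b|)$. So \eqref{e-comm} gives
\[
\norm{a}^2-\norm{b}^2=\re(i\ell\nabla_Tg\,|\,g)+t\int_X(\cL\varphi)|g|^2dV+O\bigl(\norm{g}(\norm{a}+\norm{b}+\norm{g})\bigr).
\]
We absorb $\norm{g}\norm{b}$ in $\norm{b}^2$ and use Lemma~\ref{l-weight}. The result is
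\[
t\norm{g}^2+\re(i\ell\nabla_Tg\,|\,g)\leq C_0t\int_X\ell|g|^2dV+2\norm{a}^2+C\norm{g}^2 .
\]
Finally,
\[
\int_X\ell|g|^2dV=(\ell\Lambda^{1/2}g\,|\,\Lambda^{-1/2}g)+O(\norm{g}^2_{-1/2})\leq CM(g)^{1/2}\norm{g}_{-1/2}+C\norm{g}_{-1/2}^2 ,
\]
and \eqref{e-basic} follows. For $\varepsilon=-$, use the same identity with $-t$ in place of $t$, and exchange the roles of $a$ and $b$.
\end{proof}

We now show that an operator of type $\varepsilon$ is globally hypoelliptic on $\Sigma^\varepsilon$, with no loss of derivatives. It is important later that its term of order zero is an arbitrary matrix.

\begin{thm}\label{t-hypo}
Let $L$ be of type $\varepsilon$, let $\Psi$ be a pseudodifferential operator of order zero with $\WF(\Psi)\cap\Sigma^{-\varepsilon}=\emptyset$, and let $s,m\in\R$. If $g\in H^{-m}$ and $Lg\in H^s$, then $\Psi g\in H^s$ and
\[
\norm{\Psi g}_s\leq C\bigl(\norm{Lg}_s+\norm{g}_{-m}\bigr).
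\]
\end{thm}

\begin{proof}
Put $E=\norm{Lg}_s+\norm{g}_{-m}$. Since $L$ is elliptic outside $\Sigma$, it is enough to treat one $\Psi$ with $\Psi=I$ near $\Sigma^\varepsilon$. We take it with scalar principal symbol and with $\WF(\Psi)$ inside an open cone where the principal symbol of $\Lambda$ is $\varepsilon\tau$. Let $\Psi'$ be an operator on the target bundle with the same properties and the same principal symbol. Then $L\Psi-\Psi'L$ has order zero and its wave front set misses $\Sigma$. Hence $\norm{L\Psi g}_s\leq CE$.

Fix an integer $n\geq|s|+|m|+1$. For $0<\delta\leq1$ put
\[
B_\delta=\Lambda^s(1+\delta\Lambda)^{-n},\qquad g_\delta=e^{t\varphi}B_\delta\Psi g\in H^1 .
\]
The operators $K_\delta=L-B_\delta LB_\delta^{-1}$ form a bounded family of order zero which does not involve $t$. For fixed $t$, the operators $e^{t\varphi}K_\delta e^{-t\varphi}-K_\delta$ form a bounded family of order $-1$. Since
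\[
e^{t\varphi}Le^{-t\varphi}g_\delta=e^{t\varphi}B_\delta L\Psi g+e^{t\varphi}K_\delta e^{-t\varphi}g_\delta ,
\]
we get, uniformly in $\delta$,
\begin{equation}\label{e-conj}
\norm{e^{t\varphi}Le^{-t\varphi}g_\delta}\leq C_t\norm{L\Psi g}_s+C\norm{g_\delta}+C_t\norm{g_\delta}_{-1}.
\end{equation}
Next, $\Lambda-\varepsilon i\nabla_T$ is the sum of an operator of order zero and an operator whose wave front set misses $\WF(\Psi)$. Therefore
\[
\varepsilon\re(i\ell\nabla_Tg_\delta\,|\,g_\delta)\geq M(g_\delta)-C\norm{g_\delta}^2-C_tE^2 .
\]
Inserting both estimates in \eqref{e-basic}, we find
\[
t\norm{g_\delta}^2\leq C\norm{g_\delta}^2+C_t\norm{g_\delta}_{-1/2}^2+C_tE^2 .
\]
Fix $t\geq C+2$. Since $\norm{g_\delta}_{-n}\leq C_tE$, interpolation bounds the middle term on the right by $\norm{g_\delta}^2+C_t'E^2$. Thus $\norm{g_\delta}$ is bounded by a multiple of $E$, uniformly in $\delta$. Let $\delta\to0$.
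\end{proof}

The other consequence of Lemma~\ref{l-basic} that we need is a Poincar\'e inequality, valid on both halves of $\Sigma$.

\begin{lem}\label{l-poinc}
For $v\in C^\infty(X)$,
\[
\norm{v}_{1/2}\leq C\bigl(\norm{\db v}_{1/2}+\norm{\ell^{1/2}\Lambda v}+\norm{v}\bigr).
\]
\end{lem}

\begin{proof}
Apply \eqref{e-basic} to $L=\db$ and $g=e^{t\varphi}\Lambda^{1/2}v$. As in \eqref{e-conj},
\[
\norm{e^{t\varphi}\db e^{-t\varphi}g}\leq C_t\norm{\db v}_{1/2}+C\norm{g}+C_t\norm{v}.
\]
The principal symbol of $\ell(\Lambda+iT)$ is nonnegative, so $-\re(i\ell Tg\,|\,g)\leq M(g)+C\norm{g}^2$ by the sharp G\aa rding inequality. Also $M(g)\leq C_t(\norm{\ell^{1/2}\Lambda v}^2+\norm{v}^2)$ and $\norm{g}_{-1/2}\leq C_t\norm{v}$. It remains to fix $t$ large.
\end{proof}

\section{Spectral theory for $\hB$ and the proof of Theorem~\ref{t-spec}}\label{s-spec}

We state the key estimate in a way that can be passed to limits.

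\begin{defn}
The CR structure has \emph{property} ${\rm E}(n_0,C_*)$ if every subspace of $C^\infty(X)$ of dimension $n_0+1$ contains a function $u\neq0$ with
\begin{equation}\label{e-E}
\norm{\db u}_{1/2}\leq C_*\norm{\hB u}_{1/2}.
\end{equation}
\end{defn}

\begin{thm}\label{t-key}
If $\Pf\geq0$, then ${\rm E}(n_0,C_*)$ holds for some $n_0$ and $C_*$.
\end{thm}

\begin{proof}
\emph{Step 1. A coercive operator.} Put
\[
\en{v}^2=\norm{v}^2_{1/2}+\norm{\db v}_{1/2}^2+\norm{\ell^{1/2}\Lambda v}^2 .
\]
With $R$ as in Lemma~\ref{l-adj}, for smooth $v$ we have
\[
(D\db v\,|\,\Lambda v)=\norm{\db v}_{1/2}^2+(\db v\,|\,Rv).
\]
By Lemma~\ref{l-R}, interpolation and the bound $\norm{\db v}_{-1}\leq C\norm{v}$,
\[
\norm{Rv}_{-1/2}\leq C\bigl(\norm{\db v}_{-1/2}+\norm{v}\bigr)\leq\tfrac14\norm{\db v}_{1/2}+C\norm{v}.
\]
Together with Lemma~\ref{l-poinc}, this gives constants $c_1,C_1>0$ such that
\[
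\re(D\db v+\ell\Lambda v\,|\,\Lambda v)\geq2c_1\en{v}^2-C_1\norm{v}^2 .
\]
Let $\Pi$ be the spectral projection of $\Lambda$, on functions, for the interval $[0,C_1/c_1]$. It has finite rank, and $C_1\norm{v}^2\leq C_1(\Pi v\,|\,\Lambda v)+c_1\norm{v}^2_{1/2}$. For $\delta>0$ put
\[
L_\delta=D\db+\ell\Lambda+C_1\Pi+\delta\Lambda^2 .
\]
Then
\begin{equation}\label{e-coer}
\re(L_\delta v\,|\,\Lambda v)\geq c_1\en{v}^2,\qquad\text{hence}\qquad \en{v}\leq c_1^{-1}\norm{L_\delta v}_{1/2}.
\end{equation}
The operator $L_\delta$ is elliptic with positive principal symbol, so it has index zero. By \eqref{e-coer} it is a bijection of $C^\infty(X)$.

\emph{Step 2. Correction of $u$.} Let $F\subset C^\infty(X)$ be a finite dimensional subspace. For $u\in F$ put
\[
\psi=\db u,\qquad f=D\psi,\qquad v_\delta=L_\delta^{-1}f .
\]
By \eqref{e-coer}, there is one sequence $\delta\to0$ along which, for all $u\in F$, $v_\delta$ converges weakly in $\V$ to some $v$ and $\ell^{1/2}\Lambda v_\delta$ converges weakly in $L^2$ to some $G$. The limits depend linearly on $u$ and satisfy
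\begin{equation}\label{e-corr}
f=D\db v+\ell^{1/2}G+C_1\Pi v,\qquad \norm{\db v}_{1/2}+\norm{G}\leq2c_1^{-1}\norm{f}_{1/2}.
\end{equation}
Let $F_0=\{u\in F;\ \Pi v=0\}$. Its codimension in $F$ is at most $\rank\Pi$. For $u\in F_0$ we have $u-v\in\V$ and $D\db(u-v)=\ell^{1/2}G$. So \eqref{e-use} gives $Q(\psi-\db v)\leq\norm{G}^2$. As $Q$ is bounded on $H^{1/2}$, \eqref{e-corr} now yields
\begin{equation}\label{e-Qbound}
Q(\psi)\leq C\norm{f}_{1/2}\bigl(\norm{f}_{1/2}+\norm{\psi}_{1/2}\bigr),\qquad u\in F_0 .
\end{equation}
Here and below the constants do not depend on $F$.

\emph{Step 3. The estimate.} The principal symbol of $\Lambda-\cT$ vanishes near $\Sigma^+$. So $\Lambda-\cT=\Lambda\Psi+S$, where $\Psi$ and $S$ have order zero and $\WF(\Psi)\cap\Sigma^+=\emptyset$. Since $D$ is of type $-$, \eqref{e-Qparts} and Theorem~\ref{t-hypo} give
\[
\norm{\psi}_{1/2}^2-Q(\psi)=(\psi\,|\,(\Lambda-\cT)\psi)\leq C\norm{\psi}_{1/2}\bigl(\norm{f}_{1/2}+\norm{\psi}\bigr).
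\]
Adding \eqref{e-Qbound}, we get
\begin{equation}\label{e-withD}
\norm{\psi}_{1/2}\leq C\bigl(\norm{D\psi}_{1/2}+\norm{\psi}\bigr),\qquad u\in F_0 .
\end{equation}
Now $D=\db^\dagger+\Lambda^{-1}R^*$. By Lemma~\ref{l-R} and interpolation,
\[
\norm{\Lambda^{-1}R^*\psi}_{1/2}\leq C\bigl(\norm{D\psi}_{-1/2}+\norm{\psi}\bigr)\leq\tfrac12\norm{D\psi}_{1/2}+C\norm{\psi}.
\]
Hence \eqref{e-withD} implies
\[
\norm{\psi}_{1/2}\leq C_2\bigl(\norm{\db^\dagger\psi}_{1/2}+\norm{\psi}\bigr),\qquad u\in F_0 .
\]
Let $\Pi'$ be the spectral projection of $\Lambda$, on $(0,1)$ forms, for $[0,4C_2^2]$. If $\Pi'\psi=0$, then $C_2\norm{\psi}\leq\frac12\norm{\psi}_{1/2}$. Put $n_0=\rank\Pi+\rank\Pi'$ and $C_*=2C_2$. If $\dim F=n_0+1$, some nonzero $u\in F_0$ satisfies $\Pi'\db u=0$, and \eqref{e-E} holds for this $u$.
\end{proof}

In this proof the hypothesis $\Pf\geq0$ was used only through \eqref{e-use}, which contains no constant. This is the reason for the following uniformity.

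\begin{thm}\label{t-unif}
Let $T^{1,0}_jX$ be pseudoconvex structures with nonnegative Paneitz forms which converge to $T^{1,0}X$. Then there are $n_0$ and $C_*$ such that ${\rm E}(n_0,C_*)$ holds for $T^{1,0}_jX$ for all large $j$, and also for $T^{1,0}X$.
\end{thm}

\begin{proof}
We first fix the auxiliary data for large $j$. We keep $T$ and normalize $\theta_j$ by $\theta_j(T)=1$. We choose the metric on $T^{1,0}_jX$ for which the volume form is $dV$. We identify the bundle of $(0,1)$ forms of $T^{1,0}_jX$ with that of $T^{1,0}X$ by projection, rescaled to be an isometry. We can then use the same operators $\Lambda$, and so the same Sobolev norms, for all these structures, because $\Sigma_j$ lies in the cone where the principal symbol of $\Lambda$ is $|\tau|$.

The functions $\ell_j$ converge to $\ell$, and $\ell$ is positive somewhere. As $\ell_j$ does not change sign, $\ell_j\geq0$. The coefficients of $\ol\partial_{b,j}$, $D_j$, $\cT_j$ and $\cL_j$ converge in $C^\infty$. In particular $\cL_j\varphi>1-C_0\ell_j$ for large $j$, with the same $\varphi$ and $C_0$. The operators $R_j$ of Lemma~\ref{l-adj} form a bounded family of order one whose principal symbols vanish on $\Sigma_j$, so their symbols are $O(1+|p_j|)$ uniformly. The microlocal cutoffs in the proofs of Theorems~\ref{t-hypo} and \ref{t-key} can be taken independent of $j$, and $\ol\partial_{b,j}$, $D_j$ are uniformly elliptic outside any fixed conic neighbourhood of $\Sigma$.

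Every constant in Lemmas~\ref{l-R}, \ref{l-basic}, \ref{l-poinc} and Theorems~\ref{t-hypo}, \ref{t-key} is determined by $\varphi$, $C_0$, these ellipticity bounds and finitely many symbol seminorms. Thus $n_0$ and $C_*$ can be chosen independent of $j$.

Finally, let $F\subset C^\infty(X)$ have dimension $n_0+1$. Choose $u_j\in F$ with $\norm{u_j}=1$ satisfying \eqref{e-E} for $T^{1,0}_jX$. A subsequence converges in $F$, and its limit satisfies \eqref{e-E} for $T^{1,0}X$.
\end{proof}

\begin{thm}\label{t-range}
The operator $\hB$ with domain $C^\infty(X)$ is essentially self-adjoint in $H^{1/2}(X)$. If ${\rm E}(n_0,C_*)$ holds, its spectral projection for $]0,C_*^{-2}[$ has rank at most $n_0$. Moreover there is $C>0$ such that for every $u\in\V$ there is $u'\in\V$ with
\begin{equation}\label{e-range}
\db u'=\db u,\qquad\norm{u'}_{1/2}\leq C\norm{\db u}_{1/2}.
\end{equation}
\end{thm}

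\begin{proof}
Let $B=\Lambda^{1/2}\db\Lambda^{-1/2}$, so that $\hB$ is unitarily equivalent to $B^*B$ in $L^2$. The operator $\mathcal D=B+B^*$, acting on pairs of a function and a $(0,1)$ form, is a symmetric pseudodifferential operator of order one. The symmetric hyperbolic system $\partial_tg=i\mathcal Dg$ defines a unitary group which preserves smooth sections and commutes with $\mathcal D$ \cite[Chapter IV]{Tay}. By Chernoff's lemma \cite[Lemma 2.1]{Che}, the existence of such a group implies that all powers of $\mathcal D$ are essentially self-adjoint on smooth sections. Since $\mathcal D^2=B^*B\oplus BB^*$, the first statement follows. We denote the closure by $\hB$ again.

Suppose that the range of the spectral projection contains a subspace of dimension $n_0+1$. The Hermitian form
\[
(\Lambda\hB u\,|\,u)-C_*^2\norm{\hB u}^2_{1/2}
\]
is positive definite on it. Approximating a basis in the graph norm, we find a subspace of $C^\infty(X)$ of the same dimension on which the form is positive definite. As $(\Lambda\hB u\,|\,u)=\norm{\db u}^2_{1/2}$, this contradicts ${\rm E}(n_0,C_*)$.

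So $0$ is isolated in the spectrum of $\hB$. By approximation in the graph norm, elements of ${\rm Ker}\,\hB$ are annihilated by $\db$. For smooth $u$, the component $u'$ of $u$ orthogonal to ${\rm Ker}\,\hB$ therefore satisfies \eqref{e-range}. The general case follows by density.
\end{proof}

Theorem~\ref{t-spec} follows from Theorems~\ref{t-unif} and \ref{t-range}. Note that a limit of pseudoconvex structures is pseudoconvex.

\section{CR functions with prescribed jets}\label{s-jets}

In this section we assume in addition that \eqref{e-range} holds, and we prove that $X$ is embeddable.

\begin{thm}\label{t-dual}
Let $\nu\in\mathscr D'(X)$ satisfy $(\nu\,|\,u)=0$ for every smooth CR function $u$. Then $\nu=\db^*\eta$ for some $(0,1)$ form $\eta$ with distribution coefficients.
\end{thm}

\begin{proof}
By the bipolar theorem we must show that $\mathcal R=\db^*(\mathscr D')$ is weak$^*$ closed. By the Krein--\v Smulian theorem for the Fr\'echet space $C^\infty(X)$, it is enough to show that $\mathcal R\cap H^{-s}$ is closed in $H^{-s}$ for each $s\geq1/2$.

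Let $\eta\in H^{-m}$ and suppose that $f=\db^*\eta\in H^{-s}$. Put $E=\norm{f}_{-s}+\norm{\eta}_{-m}$. We claim that
\begin{equation}\label{e-pair}
|(f\,|\,u)|\leq C_{s,m}E\,\norm{\db u}_s,\qquad u\in C^\infty(X).
\end{equation}
Choose operators $\Psi$ on functions and $\Psi'$ on forms, of order zero and with the same scalar principal symbol, equal to $I$ near $\Sigma^+$ and to $0$ near $\Sigma^-$. Then $K=\db\Psi-\Psi'\db$ has order zero and $\WF(K)\cap\Sigma=\emptyset$. Let $u'$ be as in \eqref{e-range}. By Theorem~\ref{t-hypo} for $\db$, both $\Psi u'$ and $Ku'$ are smooth, and
\[
\norm{\Psi u'}_s+\norm{Ku'}_s+\norm{u'}_{1/2}\leq C\norm{\db u}_s .
\]
Pairing the identity $\db u=\db\Psi u'+(I-\Psi')\db u-Ku'$ with $\eta$, we get
\[
(f\,|\,u)=(f\,|\,\Psi u')+\bigl((I-\Psi')^*\eta\,\big|\,\db u\bigr)-(\eta\,|\,Ku').
\]
Choose $\Psi''$ of order zero with $\Psi''=I$ near $\WF(K)$ and $\WF(\Psi'')\cap\Sigma=\emptyset$. Then $(I-\Psi'')K$ is smoothing. By Theorem~\ref{t-hypo} for $\db^*$,
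\[
\norm{(I-\Psi')^*\eta}_{-s}+\norm{\Psi''^*\eta}_{-s}\leq CE .
\]
Each of the three terms is therefore bounded as in \eqref{e-pair}, and the claim follows.

By \eqref{e-pair} and the Hahn--Banach theorem, $f=\db^*\eta'$ with $\norm{\eta'}_{-s}\leq C_{s,m}E$. Thus $\mathcal R\cap H^{-s}$ is the range of the maximal closed extension of $\db^*$ in $H^{-s}$. If $\eta$ is in the domain of this extension and is orthogonal to its kernel, then $\norm{\eta}_{-s}\leq\norm{\eta'}_{-s}$. Taking $m=s+1$ we obtain
\[
\norm{\eta}_{-s}\leq C\bigl(\norm{\db^*\eta}_{-s}+\norm{\eta}_{-s-1}\bigr).
\]
By Rellich's theorem the last term can be dropped, so the range is closed.
\end{proof}

We call a smooth section \emph{flat} at a point if it vanishes there to infinite order.

\begin{thm}\label{t-jets}
Let $S\subset X$ be a finite set, and let $f\in C^\infty(X)$ be such that $\db f$ is flat at each point of $S$. For every $m\in\mathbb N$ there is a smooth CR function on $X$ with the same $m$-jet as $f$ at each point of $S$.
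\end{thm}

\begin{proof}
By duality in the finite dimensional space of jets, it is enough to prove that $(\nu\,|\,f)=0$ for every distribution $\nu$ supported in $S$ which annihilates the smooth CR functions. By Theorem~\ref{t-dual}, $\nu=\db^*\eta$.

\emph{Step 1. The singularities of $\eta$.} Let $x_0\in S$. Solve $\ol Zh=0$ in formal power series at $x_0$, with linear data on a noncharacteristic surface, and apply Borel's theorem. This gives smooth functions $z,w$ vanishing at $x_0$ such that $\db z$, $\db w$ are flat at $x_0$ and
\[
dz(x_0)=\theta^1(x_0),\qquad dw(x_0)=\theta(x_0).
\]
Near $x_0$, the function $|z|^2+|w|^2$ is comparable to ${\rm dist}(\cdot,x_0)^2$.

Fix an integer $n$ larger than the order of $\nu$. For each $x_0\in S$ take a cutoff function $\chi_{x_0}$ of small support, equal to $1$ near $x_0$. Let $h_1,\ldots,h_q$ be the functions $\chi_{x_0}z^n$ and $\chi_{x_0}w^n$, for $x_0\in S$, together with $1-\sum\chi_{x_0}$. Then $\ol h_j\nu=0$, and $\db h_j$ is flat on $S$. The function $\rho=\sum|h_j|^2$ is positive outside $S$ and comparable to ${\rm dist}(\cdot,S)^{2n}$. A section which is flat on $S$ stays smooth after division by $\rho$. Hence
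\[
\db h_j=\sum_{l}h_l\beta_{jl},\qquad\text{where }\beta_{jl}=\rho^{-1}\ol h_l\,\db h_j\ \text{ is smooth on }X .
\]
From $\db^*(\ol h\eta)=\ol h\,\db^*\eta-\langle\eta,\db h\rangle$ we see that the forms $\eta_j=\ol h_j\eta$ satisfy
\[
\db^*\eta_j+\sum_l\langle\eta_l,\beta_{jl}\rangle=0,\qquad j=1,\ldots,q .
\]
This is a homogeneous system of type $-$ on all of $X$. By Theorem~\ref{t-hypo}, $\WF(\eta_j)\subset\Sigma^+$. Since $\rho\eta=\sum h_j\eta_j$, we conclude that
\begin{equation}\label{e-WF}
\WF(\rho\eta)\subset\Sigma^+ .
\end{equation}

\emph{Step 2. Testing with wave packets.} Fix $x_0\in S$ and let $\nu_0$ be the part of $\nu$ supported at $x_0$. Take coordinates $x$ centred at $x_0$ and put $\xi_0=\theta(x_0)\in\Sigma^-$. Let $\chi\in C^\infty_0(\R^3)$ equal $1$ near $0$. For large $k$ put
\[
\chi_k(x)=\chi(k^{3/4}x),\qquad u_k=\chi_ke^{ikw}f .
\]
Then $\db u_k=\rho v_k$, with the smooth form
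\[
v_k=e^{ikw}\rho^{-1}\bigl(f\,\db\chi_k+\chi_k(ikf\,\db w+\db f)\bigr).
\]
We have $w=\xi_0\cdot x+O(|x|^2)$, and $|x|$ is comparable to $k^{-3/4}$ on the support of $\db\chi_k$. Hence $v_k=e^{ik\xi_0\cdot x}b_k$, where $|\partial^\alpha b_k|\leq C_\alpha k^{2n+1+3|\alpha|/4}$ for all $\alpha$. It follows that for every $r>0$
\[
|\widehat{v_k}(\xi)|\leq C_rk^{2n+1}\bigl(1+k^{-3/4}|\xi-k\xi_0|\bigr)^{-r}.
\]
After multiplication by a fixed cutoff function at $x_0$, the Fourier transform of $\rho\eta$ has polynomial growth, and by \eqref{e-WF} it decreases rapidly in a conic neighbourhood of $\xi_0$. Parseval's formula gives
\[
(\nu_0\,|\,e^{ikw}f)=(\nu\,|\,u_k)=(\eta\,|\,\db u_k)=(\rho\eta\,|\,v_k)\longrightarrow0,\qquad k\to\infty .
\]
The left side is a polynomial in $k$, because $\nu_0$ is supported at $x_0$ and $w(x_0)=0$. So it vanishes identically. Its value at $k=0$ is $(\nu_0\,|\,f)$. Summing over $S$, we get $(\nu\,|\,f)=0$.
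\end{proof}

\begin{cor}\label{c-emb}
Under the assumptions of this section, $X$ is embeddable.
\end{cor}

\begin{proof}
Apply Theorem~\ref{t-jets} to the functions $z,w$ of its proof, cut off near $x_0$. We get two global CR functions which embed a neighbourhood of $x_0$ in $\C^2$. Apply it also to a function which is $0$ near one point and $1$ near another. We see that CR functions separate points. By compactness, finitely many of them embed $X$.
\end{proof}

\section{Complex fillings and the proofs of Theorems~\ref{t-main} and \ref{t-closed}}

We say that $X$ \emph{bounds} a compact complex surface $\Omega$ if $X$ is the smooth boundary of $\Omega$, with the induced CR structure, and $\Omega$ lies on the pseudoconvex side. The boundary orientation is then the one given by $dV$.

\begin{thm}\label{t-bound}
If $X$ bounds a compact connected complex surface $\Omega$, then $\Pf\geq0$. A function $u\in C^\infty(X)$ satisfies $\Pf(u)=0$ if and only if $u=U|_X$ for some $U\in C^\infty(\Omega)$ with $\partial\ol\partial U=0$.
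\end{thm}

\begin{proof}
Let $\omega$ be the $(1,1)$ form of any Hermitian metric on $\Omega$. For $u\in C^\infty(X)$ let $U\in C^\infty(\Omega)$ solve
\[
\partial\ol\partial U\wedge\omega=0,\qquad U|_X=u .
\]
This is the Dirichlet problem for a real elliptic operator with no term of order zero, so it is uniquely solvable. The pullback of $\ol\partial U$ to $X$ is $\alpha=\db u+(\mathcal Nu)\theta$, where $\mathcal Nu=\ol\partial U(T)$ is a combination of tangential and normal derivatives of $U$. The Dirichlet to Neumann map is a classical pseudodifferential operator of order one, and hence so is $\mathcal N$. On a surface, primitive $(1,1)$ forms are anti-self-dual. So Stokes' theorem gives
\begin{equation}\label{e-hodge}
Q(\db u+(\mathcal Nu)\theta)=\int_\Omega\partial\ol\partial U\wedge\ol{\partial\ol\partial U}=-\int_\Omega|\partial\ol\partial U|^2\,\frac{\omega^2}{2}\leq0 .
\end{equation}
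Thus $\Pf(u)\geq0$, and $\Pf(u)=0$ forces $\partial\ol\partial U=0$. Conversely, if $\partial\ol\partial U=0$ then $d\alpha=0$. In that case $Q(\alpha+\lambda\theta)=\int\ell|\lambda|^2dV\geq0$ for all $\lambda$, and $\Pf(u)=0$.

Now let $u\in\V$. Choose smooth $u_n\to u$ in $\V$ and put $\lambda_n=\mathcal Nu_n$. Let $\mathcal N'$ be an operator on $(0,1)$ forms with the same principal symbol as $\mathcal N$. Then $D^*\mathcal N-\mathcal N'\db$ has order one, so $D^*\lambda_n$ is bounded in $H^{-1/2}$. By \eqref{e-Qexp},
\begin{multline*}
Q(\db u+\lambda_n\theta)-Q(\db u_n+\lambda_n\theta)\\
=Q(\db u)-Q(\db u_n)+2\re\bigl(i(\db u-\db u_n\,|\,D^*\lambda_n)\bigr)\longrightarrow0 .
\end{multline*}
Together with \eqref{e-hodge} for $u_n$, this shows that $\Pf(u)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
Suppose that $X\subset\C^N$. The union of the orbits which are not open is compact. If it were nonempty, $|z|^2$ would attain a maximum at a point of a complex curve, which is impossible. So $X$ is a single CR orbit. Baracco's theorem \cite{Ba}, in the form given in its erratum, states that a smooth compact connected pseudoconvex-oriented CR submanifold of $\C^N$ of hypersurface type is the smooth boundary, from the pseudoconvex side, of a compact complex manifold. By Theorem~\ref{t-bound}, $\Pf\geq0$.

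Conversely, suppose that $X$ is a single CR orbit and $\Pf\geq0$. By Theorems~\ref{t-key} and \ref{t-range}, \eqref{e-range} holds. By Corollary~\ref{c-emb}, $X$ is embeddable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-closed}]
The limit is pseudoconvex. If it is embeddable, it is a single CR orbit by Theorem~\ref{t-main}. Suppose conversely that it is a single CR orbit. By Theorem~\ref{t-main}, each $T^{1,0}_jX$ has nonnegative Paneitz form. By Theorem~\ref{t-unif}, the limit has property ${\rm E}(n_0,C_*)$. By Theorem~\ref{t-range} and Corollary~\ref{c-emb}, it is embeddable.
\end{proof}

\end{document}
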